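\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notat}[thm]{Notation}
\newtheorem{hyp}[thm]{Hypothesis}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\Mhat}{\widehat{M}}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Rat}{RatCurves}
\DeclareMathOperator{\ev}{ev}

\begin{document}

\title[Unirationality of spaces of rational curves]{Unirationality of
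spaces of rational curves on hypersurfaces of low degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Harris and Starr proved that the spaces of rational curves on a general
hypersurface of degree $d$ in $\PP^n$ are rationally connected if
$d^2+d+2\leq n$. We prove that if $n$ is at least an explicit function
of $d$ alone, then on every smooth hypersurface the spaces of rational
curves of all degrees are unirational.
\end{abstract}

\maketitle
\tableofcontents

\section{Statement of results}\label{sec-results}

Let $X\subset\PP^n$ be a smooth complex hypersurface of degree $d$.
Inside the Kontsevich stack $\Mbar_{0,k}(X,e)$ lies the open substack
$\MM_{0,k}(X,e)$ of maps with smooth domain, and inside $\MM_{0,0}(X,e)$
lies the scheme $\Rat^e(X)$ of smooth rational curves of degree $e$.
For projective spaces, and for quadrics of dimension at least $3$, Kim
and Pandharipande \cite{KP} showed that $\Rat^e(X)$ is rational. For
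$d\geq 3$, Harris and Starr \cite[theorem 1.1]{HS} showed that it is
rationally connected, provided that $X$ is general and $d^2+d+2\leq n$
(in the published version, $d^2+d+1\leq n$).

Later work improved the inequality. Starr \cite{S2} reached
$d^2\leq n$ for general $X$. De Jong and Starr \cite{dJS} treated a
distinguished component of the space of curves of degree $e\geq 2$ on
every smooth $X$ with $d^2\leq n+1$. These papers, and the paper of
DeLand \cite{DeL}, also prove rational connectedness of spaces of curves
through general points. Little room is left in this direction, since the
canonical class of $\Mbar_{0,0}(X,e)$ is big for most $e$ when $X$ is
general, $d^2\geq n+2$ and $d\leq n-4$ \cite{S1}.

None of these results for $d\geq 3$ gives a parametrization of the
moduli space. In this paper we strengthen the conclusion of the theorem
of Harris and Starr from rational connectedness to unirationality. Put
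\[
n_0(d)=(8d+8)^{\,d\cdot 3^{(d-1)/2}}.
\]

\begin{thm}\label{thm-main}
Let $d\geq 3$ and $n\geq n_0(d)$, and let $X\subset\PP^n$ be any smooth
hypersurface of degree $d$. Then for all $e\geq 1$ and $k\geq 0$, the
spaces $\Mor_e(\PP^1,X)$, $\Rat^e(X)$ and $\MM_{0,k}(X,e)$ are
irreducible and unirational. If $X$ is general, the same is true of
$\Mbar_{0,k}(X,e)$.
\end{thm}

The irreducibility is known \cite{BV,BS,HRS}; what is new is the
unirationality. The proof also gives a unirational form of rational
simple connectedness, and a result in positive genus.

\begin{thm}\label{thm-points}
Let $X$ be as in theorem~\ref{thm-main}, let $k\geq 1$ and let
$e\geq 4k$. Then $\ev:\MM_{0,k}(X,e)\to X^k$ is dominant, and its general
fiber is irreducible and unirational.
\end{thm}

\begin{thm}\label{thm-genus}
Let $X$ be as in theorem~\ref{thm-main}. Let $C$ be any smooth,
connected, projective curve of genus $g\geq 1$, and let $L$ be any line
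bundle on $C$ of degree $e\geq 8g$. Then the scheme of morphisms
$f:C\to X$ with $f^*\OO(1)\cong L$ has a unirational component which is
generically smooth of the expected dimension $(n+1-d)e+n(1-g)-1$.
\end{thm}

The essential point is that $n_0(d)$ does not depend on $e$. The space
$\Mor_e(\PP^1,X)$ is defined by $de+1$ equations of degree $d$ in
$(n+1)(e+1)$ variables. The classical constructions for complete
intersections, for which see \cite{PS}, need a number of variables that
grows faster than linearly in the number of equations. We know of no
earlier unirationality theorem that is uniform in $e$ for any
$d\geq 3$.

Since $\Mor_e(\PP^1,X)$ dominates $X$, the size of $n_0(d)$ should be
compared with what is known for $X$ itself. Following Morin \cite{Mo}
and Harris, Mazur and Pandharipande \cite{HMP}, Beheshti and Riedl
\cite{BR} proved that every smooth $X$ is unirational if $n\geq 2^{d!}$.
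Cheng \cite{Ch} proved that a general $X$ is unirational if $d\geq 6$
and $n\geq 2^{(d-1)2^{d-5}}$. The number $n_0(d)$ is less than the first
bound for all $d\geq 6$. Because $\sqrt3<2$, it is less than the second
for all large $d$. So for large $d$, theorem~\ref{thm-main} is new even
as a statement about $X$.

On the other hand, our range is much smaller than the range for rational
connectedness, so theorem~\ref{thm-main} does not contain the theorem of
Harris and Starr. One would like to have its conclusion whenever
$d^2\leq n+1$. We cannot prove this; it would imply that $X$ is
unirational in that range. (The preprint \cite{Ma} asserts that all
complex rationally connected varieties are unirational. We have not
verified that assertion and make no use of it.)

Here is the idea of the proof. Let $F$ be the equation of $X$, and
regard a map as a vector $f$ of sections of a line bundle
$L=A\otimes B$, where $A$ and $B$ have about equal degree. We move $f$ to
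$f+\sum s_xw_x$, where the $w_x$ are vectors of sections of $A$ with
values in a fixed linear subspace of $X$, and the $s_x$ are sections of
$B$. If the derivatives of $F$ of order at least $2$ in the directions
$w_x$ vanish along $f$, then the equation $F(f+\sum s_xw_x)=0$ is linear
in $s$. It amounts to about $de$ scalar equations, and each $s_x$
supplies about $e/2$ unknowns. So a number of directions $w_x$
independent of $e$ suffices to solve it. The vanishing of the
derivatives is a new system of equations, of degree at most $d-2$ in
$f$, and we repeat the process until the equations are linear in $f$.
The required nondegeneracy is checked on a single explicit hypersurface,
which occurs as a linear section of every smooth $X$.

\subsection{Sources and conventions}
The use of a large linear subspace to lower the degree goes back to
Morin \cite{Mo}. Our basic step is a version, with linear spaces in
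place of lines and curves in place of points, of the classical
construction by highly tangent lines that is developed in \cite{Ch}.
Trading equations for more equations of lower degree is in the spirit of
Brauer \cite{Br}. Lemma~\ref{lem-section} is essentially a theorem of
Starr \cite{S3}, and lemma~\ref{lem-fiber} follows a method of
\cite{dJS}. We include proofs of both.

All schemes are of finite type over $\CC$. An integral scheme or stack
is \emph{unirational} if it admits a dominant morphism from an open
subset of an affine space. Throughout, $d\geq 3$, the vector space $V$
has dimension $n+1$, and $F\in\Sym^dV^\vee$ defines the smooth
hypersurface $X$ in the space $\PP^n$ of lines in $V$. The derivative in
the direction $v\in V$ is written $\partial_v$.

\section{Linear sections}\label{sec-sections}

\begin{notat}
For a linear map $\iota:E\to V$, define
\[
\delta_\iota:V\to\Sym^{d-1}E^\vee,\qquad v\mapsto(\partial_vF)\circ\iota .
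\]
Let $q_0,\dots,q_n$ be the images under $\delta_\iota$ of a fixed basis
of $V$. Let $\Theta:\Hom(E,V)\to\Sym^dE^\vee$ be the morphism
$\iota\mapsto F\circ\iota$.
\end{notat}

The derivative of $\Theta$ at $\iota$ sends a tuple of linear forms
$(\phi_0,\dots,\phi_n)$ to $\sum\phi_iq_i$. So if $\delta_\iota$ is
surjective, then $\Theta$ is smooth at $\iota$. In this case $\iota$ is
also injective, since the $q_i$ all vanish on its kernel.

\begin{lem}\label{lem-section}
Let $E$ have dimension $m\geq 1$, and suppose that
$n+1\geq m+\binom{m+d-2}{d-1}$. For every $G\in\Sym^dE^\vee$ there is a
linear map $\iota:E\to V$ such that $F\circ\iota=G$ and $\delta_\iota$ is
surjective.
\end{lem}

\begin{proof}
The maps $\iota$ with $\delta_\iota$ surjective form an open cone on
which $\Theta$ is smooth. Its image under $\Theta$ is therefore an open
cone, which is all of $\Sym^dE^\vee$ once it contains $0$. So we may
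assume that $G=0$. We use induction on $m$. For $m=1$, any point of $X$
will do.

Let $m\geq 2$, and let $E'\subset E$ be the kernel of a nonzero linear
form $h$. Let $I'$ be the scheme of maps $\iota':E'\to V$ with
$F\circ\iota'=0$ and $\delta_{\iota'}$ surjective. It is smooth, and it
is nonempty by induction. Let $I$ be the reduced scheme of injective
maps $\iota:E\to V$ with $F\circ\iota=0$ and $\iota|_{E'}\in I'$.

The restriction morphism $I\to I'$ is surjective. Indeed, to extend
$\iota'$ it suffices to find a nonzero vector $v$, in a complement of
$\iota'(E')$, such that $(\partial_v^aF)\circ\iota'=0$ for
$1\leq a\leq d$. These are $\binom{m+d-2}{d-1}$ homogeneous equations of
positive degree in $n+2-m$ unknowns, so they have a nonzero solution.
By generic smoothness, there is $\iota\in I$ at which the derivative of
$I\to I'$ is surjective. Form the $q_i$ for this $\iota$, and let
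$\bar q_i$ be their restrictions to $E'$. The tangent space of $I'$ is
the space of linear syzygies of the $\bar q_i$, and every tangent vector
to $I$ is a linear syzygy of the $q_i$. Thus every linear syzygy of the
$\bar q_i$ lifts to a syzygy of the $q_i$.

The $\bar q_i$ span all forms of degree $d-1$ on $E'$, and a power of
the irrelevant ideal has a linear presentation. So every homogeneous
syzygy of the $\bar q_i$ with entries of positive degree is a
combination of linear syzygies. Hence it lifts as well.

Consider the graded ring $R=\Sym(E^\vee)/(q_0,\dots,q_n)$. It has finite
length, because $X$ is smooth and $\iota$ is injective. We claim that
$h:R_b\to R_{b+1}$ is injective for $b\geq d-1$. Suppose that
$hP=\sum a_iq_i$, where $P$ has degree $b$ and the $a_i$ have degree
$b+2-d\geq 1$. The restrictions of the $a_i$ to $E'$ form a syzygy of
the $\bar q_i$. Subtracting a lift of it, we may assume that every $a_i$
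is divisible by $h$. Then $P\in(q_0,\dots,q_n)$, as claimed. It follows
that $R_{d-1}=0$, which says that $\delta_\iota$ is surjective.
\end{proof}

\section{Some monomials}\label{sec-monomials}

The monomials of this section index the derivatives of $F$ that will be
required to vanish. We write $|\mu|$ for the degree of a monomial $\mu$,
and $\mu_x$ for the exponent of the variable $x$ in $\mu$. Put
$\kappa=8d+8$ and $\theta=\sqrt3$.

\begin{defn}\label{defn-monomials}
We define sets $\EE_j$ of monomials of degree $j$, and disjoint sets
$W_j$ of variables, recursively. Put $\EE_0=\{1\}$ and
$\EE_1=\emptyset$. Once $\EE_j$ is defined, let $W_j$ consist of new
variables $x_{\mu,i}$, for $\mu\in\EE_j$ and $1\leq i\leq\kappa$. For
$j\geq 2$, put
\begin{align*}
\EE_j={}&\{\mu x \mid \mu\in\EE_{j-1},\ x\in W_0\cup\dots\cup W_{j-2}\}\\
&\cup\{\mu xx' \mid \mu\in\EE_{j-2},\ x,x'\in W_{j-2}\}.
\end{align*}
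Finally, put $W=W_0\cup\dots\cup W_{d-2}$ and
$\EE=\EE_0\cup\dots\cup\EE_{d-1}$, and let
$\rho_j=|W_0|+\dots+|W_j|$.
\end{defn}

\begin{lem}\label{lem-monomials}
\begin{enumerate}
\item The monomials in $\EE_j$ involve only variables in
$W_0\cup\dots\cup W_{j-2}$.
\item Let $\mu\in\EE_l$, and let $\nu$ be a monomial in the variables
$W_j$. If $l>j$, or if $l=j$ and $|\nu|\geq 2$, then
$\mu\nu\in\EE_{l+|\nu|}$.
\item If $\mu\in\EE_j$ and $x\in W_j$, then $\mu x\notin\EE_{j+1}$, and
the product $\mu x$ determines $j$, $\mu$ and $x$.
\item For all $j$ we have $\rho_j\leq\kappa^{\theta^j}$.
\end{enumerate}
\end{lem}

\begin{proof}
Item (1) is immediate by induction. For $l>j$ and $x\in W_j$ we have
$x\EE_l\subset\EE_{l+1}$, and for $x,x'\in W_j$ we have
$xx'\EE_j\subset\EE_{j+2}$. These two inclusions give (2). In (3), the
degree of $\mu x$ determines $j$, and by (1) the variable $x$ is the
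only factor of $\mu x$ in $W_j$. No monomial in $\EE_{j+1}$ has such a
factor.

For (4), note that $\rho_0=\rho_1=\kappa$. Since $|W_j|=\kappa|\EE_j|$,
for $j\geq 2$ the definition gives
\[
|W_j|\leq |W_{j-1}|\,\rho_{j-2}+|W_{j-2}|\binom{|W_{j-2}|+1}{2}.
\]
Put $h=\kappa^{\theta^{j-2}}$, so that $h\geq 32$ and
$h^{\theta-2}<2/5$. By induction,
\[
\rho_j\leq h^\theta+h^{\theta+1}+\frac{h^3+h^2}{2}
\leq h^3\Bigl(\frac1{80}+\frac25+\frac12+\frac1{64}\Bigr)
<h^3=\kappa^{\theta^j}.\qedhere
\]
\end{proof}

\section{Properties of framed maps}\label{sec-framed}

\begin{notat}
Let $P$ be a form of degree $c$ on a vector space, let $p$ be a vector,
and let $w=(w_x)_{x\in W}$ be a tuple of vectors. For a monomial $\mu$
in the variables $W$, put
\[
P_\mu(p,w)=\Bigl(\prod_{x\in W}\partial_{w_x}^{\mu_x}\,P\Bigr)(p).
\]
This is homogeneous of degree $c-|\mu|$ in $p$ and of degree $\mu_x$ in
$w_x$. With the usual multi-index notation, Taylor's formula reads
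\begin{equation}\label{eq-taylor}
P_\mu\Bigl(p+\sum_xs_xw_x,\,w\Bigr)
=\sum_\nu\frac{s^\nu}{\nu!}\,P_{\mu\nu}(p,w).
\end{equation}
\end{notat}

\begin{hyp}\label{hyp-data}
In this section and the next, $\Lambda\subset V$ is a linear subspace on
which $F$ vanishes. Also $C$ is a smooth, connected, projective curve of
genus $g$, and $A$ and $B$ are line bundles on $C$ of degree at least
$2g+k$, where $k\geq 0$.
\end{hyp}

We omit the sign $\otimes$ in products of line bundles, and put $L=AB$
and $L_j=A^dB^{d-j}$. Given
\begin{equation}\label{eq-pair}
f\in V\otimes H^0(L),\qquad w\in(\Lambda\otimes H^0(A))^W,
\end{equation}
the expression $F_\mu(f,w)$ is a section of $L_{|\mu|}$. It is zero if
$|\mu|\geq d$, because $F$ vanishes on $\Lambda$.

\begin{defn}
Let $\Mhat\subset V\otimes H^0(L)$ be the scheme of nowhere vanishing
$f$ with $F(f)=0$. A \emph{framed map} is a pair $(f,w)$ as in
\eqref{eq-pair} such that $f$ is nowhere vanishing and $F_\mu(f,w)=0$
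for all $\mu\in\EE$.
\end{defn}

The scheme $\Mhat$ is a $\mathbb{G}_m$-torsor over the scheme of
morphisms $C\to X$ that pull back $\OO(1)$ to $L$. Since $1\in\EE$, every
framed map has $f\in\Mhat$.

Let $D$ be an effective divisor on $C$ of degree at most $k$. To a pair
$(f,w)$ as in \eqref{eq-pair} we attach the following linear maps. For
$0\leq j\leq d-2$, define
\begin{gather*}
\alpha_j:H^0(B(-D))^{W_j}\to H^0(L_j(-D))^{\EE_j},\\
\alpha_j(s)_\mu=\sum_{x\in W_j}s_xF_{\mu x}(f,w).
\end{gather*}
For $\mu\in\EE_{d-1}$ the expression $F_\mu$ is linear in its first
argument, and we define
\begin{gather*}
\alpha_{d-1}:V\otimes H^0(L(-D))\to H^0(L_{d-1}(-D))^{\EE_{d-1}},\\
\alpha_{d-1}(f')_\mu=F_\mu(f',w).
\end{gather*}
Finally, let
\[
\beta:(\Lambda\otimes H^0(A(-D)))^W\to
\bigoplus_{j=1}^{d-1}H^0(L_j(-D))^{\EE_j}
\]
be the derivative with respect to $w$ of the sections $F_\mu(f,w)$, for
$\mu\in\EE\setminus\{1\}$. Explicitly, if $\dot w$ has a single nonzero
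entry $\dot w_x=y\otimes\tau$, then
\begin{equation}\label{eq-beta}
\beta(\dot w)_\mu=\mu_x\,\tau\,(\partial_yF)_{\mu/x}(f,w),
\end{equation}
which is understood to be zero if $x$ does not divide $\mu$.

\begin{defn}
A framed map is \emph{$D$-regular} if the maps
$\alpha_0,\dots,\alpha_{d-1}$ and $\beta$ are all surjective.
\end{defn}

\begin{rmk}\label{rmk-open}
This is an open condition on the framed map. All of these linear maps
are induced by maps of $\OO_C$-modules, so the condition depends only on
the isomorphism class of $\OO_C(D)$. For $C=\PP^1$ it depends only on the
degree of $D$.
\end{rmk}

\begin{lem}\label{lem-translate}
Let $0\leq j\leq d-2$. Let $(f,w)$ be a pair as in \eqref{eq-pair}, over
any base scheme, with $F_\mu(f,w)=0$ for all
$\mu\in\EE_{j+1}\cup\dots\cup\EE_{d-1}$. For $s\in H^0(B(-D))^{W_j}$, put
$f_s=f+\sum_{x\in W_j}s_xw_x$. Then $(f_s,w)$ satisfies the same
equations, and
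\[
F_\mu(f_s,w)=F_\mu(f,w)+\alpha_j(s)_\mu\qquad\text{for }\mu\in\EE_j .
\]
\end{lem}

\begin{proof}
Expand $F_\mu(f_s,w)$ by \eqref{eq-taylor}, where $\nu$ runs over the
monomials in $W_j$. Leave aside the terms with $\mu\in\EE_j$ and
$|\nu|\leq 1$. In every other term, $\mu\nu$ lies in some $\EE_l$ with
$l>j$, by lemma~\ref{lem-monomials}(2). Then $F_{\mu\nu}(f,w)$ vanishes,
by hypothesis if $l<d$ and identically if $l\geq d$.
\end{proof}

\section{The induction argument}\label{sec-induction}

In this section we show that one regular framed map produces a
unirational component of a space of maps. Besides
hypothesis~\ref{hyp-data}, we assume that $k=0$ or that $C=\PP^1$.

\begin{notat}\label{notat-T}
If $k=0$, let $T$ be a point and let $D_t=0$. If $k>0$, let $T$ be the
variety of $k$-tuples $t=(t_1,\dots,t_k)$ of distinct points of
$\AAA^1\subset\PP^1$, and let $D_t=t_1+\dots+t_k$. In this case we fix
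trivializations of $A$ and $B$ on $\AAA^1$, so that sections have values
at the $t_i$. For a line bundle $N$ formed from $A$ and $B$,
multiplication by $\prod(z-t_i)$, where $z$ is the coordinate on
$\AAA^1$, identifies $H^0(N(-D_t))$ with a vector space independent of
$t$.
\end{notat}

Call a point of a scheme \emph{good} if it has an open neighborhood that
is smooth, irreducible and unirational. If a morphism is smooth at a
good point, then the image of that point is good.

\begin{prop}\label{prop-induction}
Let $t\in T$, and let $(f,w)$ be a $D_t$-regular framed map. Let $Q$ be
the scheme of pairs $(t',f')\in T\times(V\otimes H^0(L))$ such that
\[
F(f')=0,\qquad f'(t'_i)\in\CC\cdot f(t_i)\quad\text{for }1\leq i\leq k.
\]
\begin{enumerate}
\item The point $(t,f)$ of $Q$ is good.
\item If $k=0$, then $\Mhat$ has dimension $(n+1)h^0(L)-h^0(L^d)$ at
$f$, and the forgetful morphism from the scheme of framed maps to
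$\Mhat$ is smooth at $(f,w)$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider the schemes
\begin{align*}
H&=\{(t',f')\in T\times(V\otimes H^0(L))
 \mid f'(t_i')\in\CC\cdot f(t_i)\text{ for all }i\},\\
\Omega&=\{(t',w')\in T\times(\Lambda\otimes H^0(A))^W
 \mid w'(t_i')=w(t_i)\text{ for all }i\}.
\end{align*}
The bundles $L(-D_{t'})$ and $A(-D_{t'})$ have no $H^1$. So $H$ is a
vector bundle over $T$, and $\Omega$ is an affine bundle over $T$. Let
$(t',f',w')$ be a point of $H\times_T\Omega$ and let $\mu\in\EE_j$, with
$j<d$. By homogeneity, the value of $F_\mu(f',w')$ at $t_i'$ is a
multiple of the value of $F_\mu(f,w)$ at $t_i$, which is zero. So on
$H\times_T\Omega$ we may regard $F_\mu$ as a function with values in
$H^0(L_j(-D_{t'}))$.

For $0\leq j\leq d-1$, let $Z_j\subset H\times_T\Omega$ be the zero
scheme of the $F_\mu$ with $\mu\in\EE_j\cup\dots\cup\EE_{d-1}$. Each
$Z_j$ contains the point $\xi=(t,f,w)$. We show by descending induction
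on $j$ that $\xi$ is a good point of $Z_j$.

The equations of $Z_{d-1}$ are linear in $f'$, so $Z_{d-1}$ is the
kernel of a map of vector bundles on $\Omega$. This map is surjective at
$(t,w)$, since there it extends $\alpha_{d-1}$. Hence, over a
neighborhood of $(t,w)$, the scheme $Z_{d-1}$ is a vector bundle. As
$\Omega$ is smooth and rational, $\xi$ is a good point of $Z_{d-1}$.

Let $j\leq d-2$, and suppose that $\xi$ is a good point of $Z_{j+1}$.
Let $\Gamma$ be the vector space $H^0(B(-D_{t'}))^{W_j}$, which is
independent of $t'$ by notation~\ref{notat-T}. It acts on
$H\times_T\Omega$ by
\[
s\cdot(t',f',w')=\Bigl(t',\,f'+\sum_{x\in W_j}s_xw'_x,\,w'\Bigr).
\]
By lemma~\ref{lem-translate}, this action preserves $Z_{j+1}$. Define
\[
Z'=\{(\zeta,s)\in Z_{j+1}\times\Gamma\mid s\cdot\zeta\in Z_j\}.
\]
By the same lemma, $Z'$ is defined in $Z_{j+1}\times\Gamma$ by the
equations
\[
\alpha_j(s)_\mu=-F_\mu(\zeta),\qquad\mu\in\EE_j,
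\]
where $\alpha_j$ is formed at $\zeta$. These equations are affine linear
in $s$, and $\alpha_j$ is surjective at $\zeta=\xi$. So over a
neighborhood of $\xi$, the scheme $Z'$ is the product of that
neighborhood with an affine space. Thus $(\xi,0)$ is a good point of
$Z'$. On the other hand, $(\zeta,s)\mapsto(s\cdot\zeta,s)$ is an
isomorphism from $Z'$ to $Z_j\times\Gamma$. Projecting to $Z_j$, we find
that $\xi$ is a good point of $Z_j$. This completes the induction.

Now $Z_0$ is the zero scheme in $Q\times_T\Omega$ of the $F_\mu$ with
$\mu\in\EE\setminus\{1\}$. The projection $Q\times_T\Omega\to Q$ is
smooth. The derivative of these equations along its fiber at $\xi$ is
$\beta$, which is surjective. Therefore $Z_0\to Q$ is smooth at $\xi$,
and (1) follows.

If $k=0$, then $\Mhat$ is open in $Q$ and the scheme of framed maps is
open in $Z_0$, so we have proved the smoothness in (2). The derivative
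of $F:V\otimes H^0(L)\to H^0(L^d)$ at $f$ sends $\sum_{x\in W_0}s_xw_x$
to $\alpha_0(s)$. So this derivative is surjective, which gives the
dimension.
\end{proof}

\section{A regular framed map}\label{sec-model}

It remains to supply the input for proposition~\ref{prop-induction}.

\begin{prop}\label{prop-model}
Suppose that $n\geq n_0(d)$. There is a subspace $\Lambda\subset V$ of
dimension at least $4$, on which $F$ vanishes, with the following
property. Let $C$ be a smooth, connected, projective curve of genus $g$,
let $k\geq 0$, and let $L$ be a line bundle on $C$ of degree
$e\geq 8g+4k$. Then there are a factorization $L=AB$ as in
hypothesis~\ref{hyp-data} and a framed map which is $D$-regular for
every effective divisor $D$ of degree at most $k$.
\end{prop}

The map will factor through a Segre fourfold $(\PP^1)^4\subset X$ which
is the same for all $C$ and $L$.

\subsection{Generating spaces of sections}
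In the polynomial ring $\CC[u_1,u_1',\dots,u_4,u_4']$, let $S_{a,b}$ be
the space of polynomials that are homogeneous of degrees $a,a,b,b$ in
the four pairs of variables. For $0\leq b\leq a\leq d$, consider the
monomials
\[
u_1^c(u_1')^{a-c}\,\tau_2\tau_3\tau_4\in S_{a,b},
\]
where $0\leq c\leq a$, where $\tau_2\in\{u_2^a,(u_2')^a\}$, and where
$\tau_l\in\{u_l^b,(u_l')^b\}$ for $l=3,4$. There are at most $\kappa$ of
them. List them as $\sigma^{a,b}_1,\dots,\sigma^{a,b}_\kappa$, with
repetitions if necessary.

Let $C$, $k$ and $L$ be as in proposition~\ref{prop-model}. Write
$L=R_1R_2R_3R_4$, where the degrees $e_l$ of the line bundles $R_l$
satisfy
\[
e_1\geq e_2\geq e_3\geq e_4\geq e_1-1 .
\]
Then $e_4=\lfloor e/4\rfloor\geq 2g+k$. So each $R_l$ is globally
generated, and it has two sections with no common zero. (They are
linearly dependent if $R_l$ is trivial.) Put $A=R_1R_2$ and $B=R_3R_4$.
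Substituting the two sections of $R_l$ for $u_l$ and $u_l'$ gives maps
$S_{a,b}\to H^0(A^aB^b)$, which we suppress from the notation.

\begin{lem}\label{lem-generate}
Let $D$ be an effective divisor of degree at most $k$, and let $N$ be
one of $A(-D)$, $B(-D)$ and $L(-D)$. For $0\leq b\leq a\leq d$,
\[
\sum_{i=1}^{\kappa}\sigma_i^{a,b}\cdot H^0(N)=H^0(NA^aB^b).
\]
\end{lem}

\begin{proof}
We use the base point free pencil trick. If two sections $u,u'$ generate
a line bundle $R$, there is an exact sequence
\[
0\to N'R^{-1}\to N'\oplus N'\to N'R\to 0
\]
for every line bundle $N'$. Hence $uH^0(N')+u'H^0(N')=H^0(N'R)$ whenever
$\deg N'\geq\deg R+2g-1$.

We have $\deg N\geq 2e_4-k\geq e_1+2g-1$. Applying the trick $a$ times
with $R=R_1$, we see that the monomials $u_1^c(u_1')^{a-c}$ times
$H^0(N)$ span $H^0(NR_1^a)$. The bundle $NR_1^a$ has degree at least
$ae_1+2g-1$, while each of $R_2^a$, $R_3^b$ and $R_4^b$ has degree
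between $0$ and $ae_1$. So we may apply the trick once with each of
these three bundles in turn, using the pure powers as generators.
\end{proof}

\subsection{The model hypersurface}
Consider the vector space
\[
E_0=S_{1,1}^\vee\oplus\bigoplus_{x\in W}S_{1,0}^\vee .
\]
Its first summand has dimension $16$, and the others have dimension $4$.
Let $f\in E_0\otimes S_{1,1}$ be the tautological element of the first
summand; its coordinates are the $16$ monomials in $S_{1,1}$. Similarly,
let $w_x\in E_0\otimes S_{1,0}$ be the tautological element of the
summand indexed by $x$.

\begin{lem}\label{lem-forms}
Let $\nu$ be a monomial in $W$, let $c\geq|\nu|$, and let $\sigma$ be a
monomial in $S_{c,c-|\nu|}$. There is a form $P=P[\nu,\sigma]$ of degree
$c$ on $E_0$, homogeneous of degree $c-|\nu|$ in the first summand, such
that
\[
P_\nu(f,w)=\sigma,\qquad P_{\nu'}(f,w)=0\quad\text{for }\nu'\neq\nu .
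\]
\end{lem}

\begin{proof}
Write $\sigma$ as a product of $c-|\nu|$ monomials in $S_{1,1}$ and
$|\nu|$ monomials in $S_{1,0}$. Regard the former as coordinates on the
first summand of $E_0$. Distribute the latter among the other summands,
with $\nu_x$ of them regarded as coordinates on the summand indexed by
$x$. Let $P$ be the product of all these coordinates, divided by $\nu!$.
Then $P(f+\sum s_xw_x)=s^\nu\sigma/\nu!$. Now compare with
\eqref{eq-taylor}.
\end{proof}

For each $\mu\in\EE\setminus\{1\}$, choose a variable $x(\mu)$ dividing
$\mu$. Let $E_1$ be a vector space with basis $y_{\mu,i}$, for
$\mu\in\EE\setminus\{1\}$ and $1\leq i\leq\kappa$, and let $\eta_{\mu,i}$
be the dual coordinates. Put $E=E_0\oplus E_1$, and regard forms on
$E_0$ or $E_1$ as forms on $E$. Define a form of degree $d$ on $E$ by
\begin{align*}
G={}&\sum_{j=0}^{d-2}\ \sum_{\mu\in\EE_j}\ \sum_{i=1}^{\kappa}
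 P\bigl[\mu x_{\mu,i},\,\sigma_i^{d,d-j-1}\bigr]\\
&+\sum_{j=1}^{d-1}\ \sum_{\mu\in\EE_j}\ \sum_{i=1}^{\kappa}
 \eta_{\mu,i}\,P\bigl[\mu/x(\mu),\,\sigma_i^{d-1,d-j}\bigr].
\end{align*}
Let $\Lambda\subset E$ be the sum of $E_1$ and all the summands of $E_0$
except the first. Every term of $G$ has positive degree in the first
summand, so $G$ vanishes on $\Lambda$. Notice that $E$, $\Lambda$ and $G$
depend only on $d$.

\begin{proof}[Proof of proposition~\ref{prop-model}]
By lemma~\ref{lem-monomials}(4), the dimension $m$ of $E$ satisfies
\[
m=16+4\rho_{d-2}+(\rho_{d-1}-\kappa)\leq 5\rho_{d-1}
\leq 5\kappa^{\theta^{d-1}}.
\]
Since $2\cdot 5^{d-1}\leq\kappa^{d-1}\leq\kappa^{\theta^{d-1}}$, it
follows that
\[
m+\binom{m+d-2}{d-1}\leq 2m^{d-1}\leq\kappa^{d\theta^{d-1}}=n_0(d).
\]
So by lemma~\ref{lem-section} we may identify $E$ with a subspace of $V$
in such a way that $F|_E=G$, and every form of degree $d-1$ on $E$ is
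the restriction of some $\partial_vF$. In particular $F$ vanishes on
$\Lambda$.

After substituting the sections of the $R_l$, the tautological elements
give a pair $(f,w)$ as in \eqref{eq-pair}. The section $f$ vanishes
nowhere, because no pair $u_l,u_l'$ has a common zero. The second sum in
$G$ vanishes on $E_0$. So lemma~\ref{lem-forms} and
lemma~\ref{lem-monomials}(3) give
\begin{equation}\label{eq-values}
F_\nu(f,w)=
\begin{cases}
\sigma_i^{d,d-j-1}&\text{if }\nu=\mu x_{\mu,i}\text{ with }
 \mu\in\EE_j,\ j\leq d-2,\\
0&\text{for all other }\nu .
\end{cases}
\end{equation}
No monomial $\mu x_{\mu,i}$ lies in $\EE$. Thus $(f,w)$ is a framed map.
Let $D$ be an effective divisor of degree at most $k$. We check the
three kinds of surjectivity.

Let $0\leq j\leq d-2$. By \eqref{eq-values} and
lemma~\ref{lem-monomials}(3), for $\mu\in\EE_j$ we have
\[
\alpha_j(s)_\mu=\sum_{i=1}^\kappa s_{x_{\mu,i}}\,\sigma_i^{d,d-j-1}.
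\]
Different $\mu$ involve disjoint sets of entries of $s$. So $\alpha_j$ is
surjective, by lemma~\ref{lem-generate} with $N=B(-D)$.

Let $\mu\in\EE_{d-1}$ and $1\leq i\leq\kappa$. Choose $v\in V$ with
$(\partial_vF)|_E=P[\mu,\sigma_i^{d-1,0}]$. For $\tau\in H^0(L(-D))$ and
$\mu'\in\EE_{d-1}$,
\[
\alpha_{d-1}(v\otimes\tau)_{\mu'}=\tau\,(\partial_vF)_{\mu'}(f,w).
\]
This equals $\tau\sigma_i^{d-1,0}$ if $\mu'=\mu$, and it is zero
otherwise. So $\alpha_{d-1}$ is surjective, by lemma~\ref{lem-generate}
with $N=L(-D)$.

Finally, let $\mu\in\EE_j$ with $1\leq j\leq d-1$, and let
$1\leq i\leq\kappa$. Put $x=x(\mu)$ and $y=y_{\mu,i}\in\Lambda$. Then
$(\partial_yF)|_E=P[\mu/x,\sigma_i^{d-1,d-j}]$. For
$\tau\in H^0(A(-D))$, let $\dot w$ have the single nonzero entry
$\dot w_x=y\otimes\tau$. By \eqref{eq-beta}, the $\mu$-component of
$\beta(\dot w)$ is $\mu_x\tau\sigma_i^{d-1,d-j}$, and all the other
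components are zero. Since $\mu_x\neq 0$, the map $\beta$ is surjective,
by lemma~\ref{lem-generate} with $N=A(-D)$.
\end{proof}

\section{Proof of the main theorem}\label{sec-proof}

From now on $n\geq n_0(d)$. We use two irreducibility theorems, whose
numerical hypotheses are then satisfied.
\begin{enumerate}
\item[(a)] If $d\geq 3$ and $n+1>(2d-1)2^{d-1}$, then for every smooth
$X$ and every $e\geq 1$, the stack $\MM_{0,0}(X,e)$ is an irreducible
local complete intersection of the expected dimension
\cite[theorem 1.1]{BS}. This sharpens \cite{BV}.
\item[(b)] If $d<(n+1)/2$ and $X$ is general, then $\Mbar_{0,k}(X,e)$ is
integral for all $e\geq 1$ and $k\geq 0$ \cite{HRS}.
\end{enumerate}

\begin{proof}[Proof of theorem~\ref{thm-main}]
Take $C=\PP^1$ and $L=\OO(e)$. The scheme $\Mhat$ is a
$\mathrm{GL}_2$-torsor over $\MM_{0,0}(X,e)$, up to the finite central
subgroup that acts trivially. So it is an irreducible local complete
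intersection by (a). Propositions~\ref{prop-model}
and~\ref{prop-induction}, with no marked points, show that $\Mhat$ has a
good point. Hence it is generically smooth, so reduced, and it is
unirational. The same follows for
$\Mor_e(\PP^1,X)=\Mhat/\mathbb{G}_m$.

For every $k\geq 0$, with $T$ as in notation~\ref{notat-T}, there is a
smooth surjection
\begin{equation}\label{eq-cover}
T\times\Mhat\to\MM_{0,k}(X,e).
\end{equation}
So $\MM_{0,k}(X,e)$ is integral and unirational. The open subset
$\Rat^e(X)$ of $\MM_{0,0}(X,e)$ is nonempty, because $X$ contains a
$3$-plane. So it too is unirational. For general $X$, the substack
$\MM_{0,k}(X,e)$ is dense in $\Mbar_{0,k}(X,e)$ by (b).
\end{proof}

\begin{rmk}
The last assertion of theorem~\ref{thm-main} fails for some smooth $X$.
The Fermat hypersurface has a point that lies on an $(n-3)$-dimensional
family of lines. Attaching $e$ of these lines to a contracted component
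gives a family of stable maps of dimension $e(n-2)-3$. If $e(d-3)>n-1$,
this exceeds the dimension $e(n+1-d)+n-4$ of $\MM_{0,0}(X,e)$, and so
$\Mbar_{0,0}(X,e)$ is reducible.
\end{rmk}

\begin{proof}[Proof of theorem~\ref{thm-genus}]
By propositions~\ref{prop-model} and~\ref{prop-induction} with $k=0$,
the scheme $\Mhat$ for $(C,L)$ has a good point, at which its dimension
is $(n+1)(e+1-g)-(de+1-g)$. Take the component through this point and
divide by $\mathbb{G}_m$.
\end{proof}

For theorem~\ref{thm-points} we need one more lemma.

\begin{lem}\label{lem-fiber}
If $k\geq 1$ and $e\geq 4k$, then $\ev:\MM_{0,k}(X,e)\to X^k$ is
dominant, and its general fiber is irreducible.
\end{lem}

\begin{proof}
We use two standard facts from \cite[section II.3]{K}. Every line in $X$
through a general point is free, and the evaluation morphism on pointed
free lines is smooth. By the second fact, the space of tuples
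$(p,\ell,q,\ell',p')$, where $\ell$ and $\ell'$ are free lines with
$p,q\in\ell$ and $q,p'\in\ell'$, is smooth. By generic smoothness, its
fiber $Y_{p,p'}$ over a general pair $(p,p')\in X^2$ is smooth. By the
first fact, $Y_{p,p'}$ is projective. The line through $p$ and $p'$ is
not in $X$, so $q$ is distinct from $p$ and $p'$ and determines the
tuple. Thus $Y_{p,p'}$ maps bijectively, and so homeomorphically, onto
the set
\[
\{q\in\PP^n\mid(\partial_q^aF)(p)=(\partial_q^aF)(p')=0
\text{ for }1\leq a\leq d\}.
\]
This is the zero set of $2d<n$ forms, so it is nonempty and connected.
Therefore $Y_{p,p'}$ is irreducible.

Fix a general point $p_0\in X$, a list of $e-2k$ lines in $X$ through
$p_0$, and a copy of $\PP^1$ with $e-k\geq 3$ distinct points. Given a
general point $(p_1,\dots,p_k)$ of $X^k$ and a point of
$\prod_iY_{p_0,p_i}$, form a stable map as follows. Contract the $\PP^1$
to $p_0$. At its $e-k$ points, attach the $e-2k$ lines and the $k$
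chains $\ell\cup\ell'$. Mark the point $p_i$ on the $i$th chain. The
pullback of $T_X$ is globally generated on every component of this tree,
so it has no $H^1$.

Let $\mathcal N\subset\Mbar_{0,k}(X,e)$ be the open substack where the
pullback of $T_X$ has no $H^1$. It is smooth over the stack of pointed
prestable curves. So it is smooth, and
$\mathcal N\cap\MM_{0,k}(X,e)$ is dense in it. By
theorem~\ref{thm-main}, this intersection is irreducible and dense in
$\MM_{0,k}(X,e)$. Hence $\mathcal N$ is irreducible, and it suffices to
prove the lemma for $\mathcal N\to X^k$.

Let $K$ be the function field of $X^k$. The generic fiber
$\mathcal N_K$ receives a $K$-morphism from the geometrically
irreducible scheme $\prod_iY_{p_0,p_i}$. In particular it is nonempty.
It is also irreducible and smooth over $K$. So the irreducible
components of $\mathcal N_{\overline K}$ are disjoint, and the Galois
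group permutes them transitively. The component that contains the image
of $\prod_iY_{p_0,p_i}$ is fixed by the Galois group. So it is the only
one.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-points}]
Take $C=\PP^1$ and $L=\OO(e)$. By proposition~\ref{prop-model} and
remark~\ref{rmk-open}, the framed maps that are $D$-regular both for
$D=0$ and for all $D$ of degree $k$ form a nonempty open subset of the
scheme of framed maps. By proposition~\ref{prop-induction}(2), applied
with no marked points, its image $U$ in $\Mhat$ is open. The image of
$T\times U$ under \eqref{eq-cover} is a dense open substack of
$\MM_{0,k}(X,e)$. So a general fiber $\Phi$ of $\ev$ contains the image
of some $(t,f)\in T\times U$. It is irreducible by
lemma~\ref{lem-fiber}. It is reduced, being the general fiber of a
morphism from an integral stack in characteristic zero.

Choose $w$ so that $(f,w)$ is a $D_t$-regular framed map, and form the
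scheme $Q$ of proposition~\ref{prop-induction}. The preimage of $\Phi$
in $T\times\Mhat$ is the open subscheme of $Q$ on which $f'$ is nowhere
vanishing. It is smooth over $\Phi$, and $(t,f)$ is a good point of it.
A unirational neighborhood of $(t,f)$ therefore has nonempty open image
in $\Phi$. Hence $\Phi$ is unirational.
\end{proof}

\end{document}
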